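\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\sxc}{sxc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Q}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Polytopes of fixed dimension with large\\ semidefinite extension complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The semidefinite extension complexity of a polytope $P$ is the least $r$ such that $P$ is a linear image of an affine section of the cone of $r\times r$ positive semidefinite matrices. It never exceeds the number of vertices. For every $\varepsilon>0$, we find a dimension $d$ and, for all large $n$, a simplicial $d$-polytope with $n$ vertices whose semidefinite extension complexity is at least $n^{1-\varepsilon}$. Consequently, a nonnegative matrix with $n$ rows and bounded rank can have positive semidefinite rank at least $n^{1-\varepsilon}$. The best earlier lower bound in any fixed dimension was of order $n^{1/4}$, due to Gouveia, Robinson, and Thomas.
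\end{abstract}

\section{Introduction}

\subsection{Statement of the main result}
A \textit{semidefinite lift of size $r$} of a polytope $P$ is a representation of $P$ as a linear image of an affine section of the cone of real symmetric $r\times r$ positive semidefinite (psd) matrices. The \textit{semidefinite extension complexity} $\sxc(P)$ is the least size of such a lift. The \textit{linear extension complexity} $\xc(P)$ is the least number of facets of a polytope that projects onto $P$. If $P$ has $n\geq2$ vertices, then
\[\sxc(P)\leq\xc(P)\leq n.\]

We show that bounding the dimension does not give any universal improvement of the exponent in this trivial estimate. Section \ref{sec:proof} contains the proof.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every $d\geq2$ and every sufficiently large $n$, some simplicial $d$-polytope $P$ with $n$ vertices satisfies
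\[\sxc(P)\geq n^{1-Cd^{-1/24}}.\]
\end{thm}

Apart from a final perturbation, the polytope is explicit and has integer vertices. The constants have not been optimized, and the bound is of interest only for very large $d$.

The \textit{psd rank} of a nonnegative matrix $M$ is the least $r$ for which there are $r\times r$ psd matrices $A_i,B_j$ with $M_{ij}=\tr(A_iB_j)$. The \textit{slack matrix} of a $d$-polytope $P$ has a row for each vertex and a column for each facet, and records the slack of the vertex in the facet inequality. Its rank is $d+1$ and its psd rank is $\sxc(P)$ (see Theorem \ref{thm:factorization}). This gives the following.

\begin{cor}\label{cor:matrix}
For $0<\varepsilon<1$ and all sufficiently large $n$, there is a nonnegative matrix with $n$ rows, rank $O(\varepsilon^{-24})$, and psd rank at least $n^{1-\varepsilon}$.
\end{cor}

\subsection{Ingredients}
The construction starts from an idea of Dobbins and Lee \cite{DL}. They draw a combinatorial cube in the plane and apply the Veronese embedding. For each combinatorial line, the nonnegative polynomial $(y-ax-b)^2$ then becomes a supporting affine function. In this way a polytope of fixed dimension inherits the Ramsey properties of the cube, and the density Hales-Jewett theorem forces its transversal ratio towards 1. Quadratic lifts of incidence structures also appear in work of Erickson on range searching \cite{Erickson} and of Bhore, Browne, and Zheng on weak $\varepsilon$-nets \cite{BBZ}.

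We also take the Veronese image of a subset of a cube, but two changes are needed. First, squares are no obstacle to a semidefinite lift. We therefore use the supporting functions $p(u-F(x))$, where $F$ is a quadratic map and $p$ is a nonnegative quartic form that is not a sum of squares, namely the form studied by Lax and Lax \cite{LL}. The use of translates of such a form against semidefinite lifts comes from Scheiderer's counterexamples to the Helton-Nie conjecture \cite{Scheiderer}. Lee, Raghavendra, and Steurer \cite{LRS} had earlier derived bounds on psd rank from bounds on sums of squares.

Second, the density Hales-Jewett theorem is replaced by two moment estimates, which give polynomial bounds. They show that the matrices of a small psd factorization vary slowly after suitable averaging, and we show that this is incompatible with the zeros of $p$. Smoothing by averages over subspaces is familiar from the work of Klartag and Regev \cite{KR}. The exponent close to 1 comes from the noncommutative Khintchine inequality \cite{LP}. We apply it in the manner of Rudelson \cite{Rudelson}, and transfer it to characters on a set with distinct sums as in the work of Harcharras \cite{Harcharras}.

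\subsection{Background}
How far the dimension of a polytope limits its extension complexity has been asked many times; see the account by Kwan, Sauermann, and Zhao \cite{KSZ}. For linear lifts, counting parameters shows that a generic $d$-polytope with $n$ vertices has $\xc(P)=\Omega(\sqrt n)$ \cite{FRT,Padrol}. This order is attained by random polytopes inscribed in a sphere \cite{KSZ}, and Shitov proved the upper bound $O(n^{2/3})$ for all polygons \cite{Shitov}.

Semidefinite lifts were related to psd rank in \cite{FMPTW,GPT}, and \cite{survey} is a survey. The worst case was studied by Gouveia, Robinson, and Thomas \cite{GRT}, who proved that a generic $d$-polytope with $n$ vertices has $\sxc(P)\geq(dn)^{1/4}$. The gap between this bound and the trivial one can be phrased as follows.

\begin{Q}\label{question:main}
For $d\geq2$, let
\[\alpha_d:=\limsup_{n\to\infty}\ \max\{\log_n\sxc(P):\textrm{$P$ is a $d$-polytope with $n$ vertices}\}.\]
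Is $\alpha_d$ ever larger than $1/4$? What is $\sup_d\alpha_d$?
\end{Q}

We are not aware of an earlier improvement on $\alpha_d\geq1/4$ for any $d$. Other lower bounds concern polytopes of growing dimension. They include the counting bound for $0/1$-polytopes by Bri\"et, Dadush, and Pokutta \cite{BDP}, the superpolynomial bound for cut polytopes in \cite{LRS}, and the exponential bound for the perfect matching polytope in the recent preprint \cite{OpenAI}.

\subsection{Implications and future directions}

\textbf{On Question \ref{question:main}.} By Theorem \ref{thm:main}, $\alpha_d\to1$ as $d\to\infty$. Thus counting parameters does not predict the worst case. Our argument gives no information in small dimensions.

\begin{Q}
What is the least $d$ with $\alpha_d>1/4$?
\end{Q}

\textbf{Comparison with linear lifts.} Kwan, Sauermann, and Zhao tentatively conjectured that $\xc(P)=O(\sqrt n)$ for all polytopes of fixed dimension \cite[Section 1]{KSZ}. Theorem \ref{thm:main} shows that such a bound fails even when semidefinite lifts are allowed. They also constructed polytopes of dimension $n^{o(1)}$ with at most $n$ vertices and $\xc(P)=n^{1-o(1)}$. Our theorem gives the same estimate for $\sxc(P)$, with a dimension that tends to infinity as slowly as we like.

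\medskip

\textbf{Rank and psd rank.} Two parties who sample from a joint distribution by measuring a shared quantum state need a number of qubits equal to the logarithm of its Hermitian psd rank, rounded up \cite{JSWZ}. The Hermitian psd rank is at least half of the real one. So Corollary \ref{cor:matrix} gives distributions of bounded rank that need $(1-\varepsilon)\log_2n-1$ qubits, although $\lceil\log_2 n\rceil$ shared classical bits suffice. The number of columns of our matrices is only bounded by a polynomial in $n$, which leaves the following open.

\begin{Q}
Does Corollary \ref{cor:matrix} hold for $n\times n$ matrices, with some bound on the rank that depends only on $\varepsilon$?
\end{Q}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Factorizations and matrix inequalities}
For a matrix, $\|\cdot\|$ is the operator norm, $\|\cdot\|_1$ is the trace norm, and $\|\cdot\|_2$ is the Frobenius norm. We write $M\preceq N$ if $N-M$ is psd. For a vector, $|\cdot|$ is the maximum norm. We put $\chi(t)=\exp(2\pi it)$, and $\EE_{x\in S}$ denotes the uniform average over $S$. We use three known results.

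\begin{thm}[Factorization theorem \cite{FMPTW,GPT}]\label{thm:factorization}
If $P$ is a polytope of positive dimension, then $\sxc(P)$ is the psd rank of its slack matrix.
\end{thm}

\begin{thm}[Powers-St{\o}rmer inequality \cite{PS}]\label{thm:PS}
Psd matrices $V_0,V_1$ satisfy $\|V_0^{1/2}-V_1^{1/2}\|_2^2\leq\|V_0-V_1\|_1$.
\end{thm}

\begin{thm}[Noncommutative Khintchine inequality \cite{LP}]\label{thm:khintchine}
For each positive integer $K$ there is a constant $C_K$ with the following property. If $N_1,\dots,N_m$ are complex square matrices of the same size and $\Phi=\sum_j\epsilon_jN_j$ with independent uniform signs $\epsilon_j$, then
\[\EE\tr\big[(\Phi\Phi^*)^K\big]\leq C_K\max\Big\{\tr\Big[\Big(\sum_jN_jN_j^*\Big)^K\Big],\ \tr\Big[\Big(\sum_jN_j^*N_j\Big)^K\Big]\Big\}.\]
\end{thm}

We apply Theorem \ref{thm:factorization} with a standard normalization.

\begin{lemma}\label{lemma:normalize}
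Let $P$ be a polytope of positive dimension. For some $1\leq r\leq\sxc(P)$, there are $r\times r$ psd matrices $A_v$, for the vertices $v$, and $B_g$, for the nonnegative affine functions $g$ on $P$, such that $B_g$ depends continuously on $g$ and
\[\tr(A_vB_g)=g(v),\qquad\EE_vA_v=I,\qquad\tr B_g=\EE_v\,g(v).\]
\end{lemma}

\begin{proof}
Theorem \ref{thm:factorization} gives the first identity when $g$ is the slack function of a facet. These functions generate the cone of nonnegative affine functions on $P$. Triangulate this cone without new rays, and extend $g\mapsto B_g$ linearly on each simplicial cone. Next, compress all matrices to the range of $W=\EE_vA_v$, and replace $A_v$ by $W^{-1/2}A_vW^{-1/2}$ and $B_g$ by $W^{1/2}B_gW^{1/2}$. This preserves the first identity and gives the second. The third follows by averaging the first.
\end{proof}

Theorem \ref{thm:main} follows from the next statement by taking $K$ as large as $d$ permits, so that $K$ has order $d^{1/24}$. For the finitely many $d$ that permit no $K$, Theorem \ref{thm:main} is trivial once $C$ is large enough.

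\begin{thm}\label{thm:construction}
Let $K>2200$ be an integer and let $d\geq\binom{2K^3+12}{8}-1$. For every sufficiently large $n$, there is a simplicial $d$-polytope with $n$ vertices and semidefinite extension complexity at least $n^{1-2200/K}$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:construction}}
The proof has seven steps. Step 1 isolates an obstruction involving a bounded number of matrices. Step 2 defines the polytope, and Steps 3 to 6 find the obstruction in any small factorization. Step 7 adjusts the dimension and the number of vertices.

\medskip

\textbf{1. A quartic with many zeros.} For $t\in\RR^4$, put $t_5=0$ and
\[p(t)=\sum_{i=1}^5\prod_{j\neq i}(t_i-t_j).\]
This quartic form is nonnegative \cite{LL}. Indeed, the expression is symmetric in five variables, and when they are in decreasing order, the first two terms have a nonnegative sum, so do the last two, and the middle term is nonnegative.

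Let $Z\subset\{0,1\}^4$ consist of the ten vectors with two or three ones, and let $e_1=(1,0,0,0)$. Then $p$ vanishes on $Z$, since each product has a zero factor, and $p(e_1)=1$. Define
\[Y=\{j\zeta,\ e_1+j\zeta\ :\ \zeta\in Z,\ j\in\{0,1,2,3,4\}\}.\]
By homogeneity,
\begin{equation}\label{eq:zeros}
p(y)\,p(y-e_1)=0\qquad\text{for all }y\in Y.
\end{equation}

\begin{lemma}\label{lemma:weights}
There are real numbers $\lambda_y$, $y\in Y$, such that $\sum_y\lambda_yp(y)=1$, and $\sum_y\lambda_yg(y)=0$ for every polynomial $g$ of degree at most 3.
\end{lemma}

\begin{proof}
No nonzero quadratic form $\sum_i\beta_it_i^2+\sum_{i<j}\beta_{ij}t_it_j$ vanishes on $Z$. Indeed, the vectors with two ones give $\beta_{ij}=-\beta_i-\beta_j$. The vectors with three ones then show that any three of $\beta_1,\dots,\beta_4$ sum to zero, so all coefficients vanish. By squaring, no nonzero linear form vanishes on $Z$ either.

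Suppose that $g$ has degree at most 4 and vanishes on $Y$. For each $\zeta\in Z$, it has five zeros on the line $\RR\zeta$, so all its homogeneous components vanish at $\zeta$. Hence $g$ has no terms of degree at most 2. The same holds for $t\mapsto g(e_1+t)$. The restriction of $g$ to $\RR e_1$ therefore has two triple roots, and must be zero. In particular, the coefficient of $t_1^4$ in $g$ is zero.

It follows that, on polynomials of degree at most 4, the coefficient of $t_1^4$ is a linear combination $\sum_y\lambda_yg(y)$ of the evaluations on $Y$. For $g=p$ this coefficient is $p(e_1)=1$.
\end{proof}

\begin{lemma}\label{lemma:obstruction}
There is an absolute constant $\theta\geq1$ with the following property. Let $U_y$, $y\in Y$, and $V_0,V_1$ be real psd matrices of any common size such that
\begin{equation}\label{eq:local}
\tr(U_yV_j)\in\conv\{p(\theta y-j\theta e_1+w):|w|\leq2\}\qquad\text{for }y\in Y,\ j\in\{0,1\}.
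\end{equation}
Then $\Delta=\sum_y\lambda_yU_y$ satisfies $\|\Delta\|^2\cdot\tr V_0\cdot\|V_0-V_1\|_1\geq1$.
\end{lemma}

\begin{proof}
All implied constants here are absolute. By \eqref{eq:local}, $\tr(U_yV_j)=\theta^4p(y-je_1)+O(\theta^3)$. With $S_j=V_j^{1/2}$, Lemma \ref{lemma:weights} gives $\tr(S_0\Delta S_0)=\theta^4+O(\theta^3)$. On the other hand, the Cauchy-Schwarz inequality and \eqref{eq:zeros} give
\[|\tr(S_0U_yS_1)|^2\leq\tr(U_yV_0)\tr(U_yV_1)=O(\theta^7).\]
Thus $\tr(S_0\Delta(S_0-S_1))=\theta^4+O(\theta^{7/2})$, which is at least 1 for large $\theta$. This trace is at most $\|\Delta\|\,\|S_0\|_2\,\|S_0-S_1\|_2$. Now square and apply Theorem \ref{thm:PS}.
\end{proof}

We fix $\lambda_y$ and $\theta$ for the rest of the proof.

\medskip

\textbf{2. Veronese embedding of a subset of the cube.} Let $q$ be a prime that is large in terms of $K$. We write $f\lesssim g$ if $f\leq C'g$ for some $C'$ depending only on $K$. Choose a prime $Q$ with $q^{400}\leq Q\leq2q^{400}$, and set
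\[k=2K^3,\qquad L=q^K,\qquad T=L^{39},\qquad R=L^{40}.\]
Let $\mathbb F$ be the field with $q^{2K^2}$ elements. Using a basis over the prime field, identify $\mathbb F$ with $\{0,\dots,q-1\}^{2K^2}$, and let
\[X=\{(\sigma,\sigma^2,\dots,\sigma^K):\sigma\in\mathbb F\}\subset\{0,\dots,q-1\}^k.\]
Then $|X|=L^{2K}$. This standard set has \textit{distinct sums}: a multiset of $K$ elements of $X$ is determined by its sum in $\ZZ^k$. Indeed, reducing the sum modulo $q$ gives the first $K$ power sums of the corresponding elements of $\mathbb F$. Since $q>K$, these determine the multiset by Newton's identities.

Let $G=\{-R,\dots,R\}^4$. Let $\nu$ be the Veronese embedding of $\RR^{k+4}$ whose coordinates are the $\binom{k+12}{8}-1$ monomials of degrees 1 to 8. Our polytope is
\[P=\conv(\nu(X\times G)).\]
Every polynomial of degree at most 8 is an affine function of $\nu$. As in \cite{DL}, applying this to squared distances shows that the image of any finite set is in convex position. So the vertices of $P$ correspond to the pairs $(x,u)\in X\times G$. Moreover, if $F:\RR^k\to\RR^4$ is a polynomial map of degree at most 2, then $p(u-F(x))$ defines a nonnegative affine function on $P$. We will prove that
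\begin{equation}\label{eq:goal}
\sxc(P)>L^{2K-4200}.
\end{equation}

\medskip

\textbf{3. Two moment estimates.} The first estimate will be used for the vertices of $P$.

\begin{lemma}\label{lemma:moment1}
Let $M_x$, $x\in X$, be $r\times r$ psd matrices. If $\omega$ is uniform on $(\RR/\ZZ)^k$ or on $(Q^{-1}\ZZ/\ZZ)^k$, then
\[\EE_\omega\Big\|\sum_x\chi(\omega\cdot x)M_x\Big\|\lesssim r^{1/(2K)}\Big(\max_x\|M_x\|\cdot\Big\|\sum_xM_x\Big\|\Big)^{1/2}.\]
\end{lemma}

\begin{proof}
Let $\Phi=\sum_x\chi(\omega\cdot x)M_x$. In the expansion of $\EE\tr[(\Phi\Phi^*)^K]$, the coefficient of $\tr(M_{x_1}\cdots M_{x_{2K}})$ is 1 if $x_1-x_2+\dots-x_{2K}=0$, and is 0 otherwise. For the second distribution this uses $Kq<Q$. Since $X$ has distinct sums, the coefficient is 1 exactly when the terms of odd index and those of even index form the same multiset.

The moment is therefore unchanged if we replace the numbers $\chi(\omega\cdot x)$ by independent uniform points $z_x$ of the unit circle, or by $\epsilon_xz_x$ with further independent signs. Condition on the $z_x$ and apply Theorem \ref{thm:khintchine} to the matrices $z_xM_x$. We get
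\[(\EE\|\Phi\|)^{2K}\leq\EE\tr\big[(\Phi\Phi^*)^K\big]\leq C_K\,r\,\Big\|\sum_xM_x^2\Big\|^K.\]
The lemma follows because $M_x^2\preceq\|M_x\|M_x$.
\end{proof}

The second estimate will be used for the affine functions. Let
\[\cC=\{0,\dots,kqQ-1\}^{4K},\qquad\text{so that}\qquad|\cC|=k^{4K}L^4Q^{4K}\lesssim L^{1604}.\]
We write $c\in\cC$ as $(c',c'')$, where $c'$ and $c''$ have $2K$ coordinates each.

\begin{lemma}\label{lemma:moment2}
Let $r\leq L^{2K}$, and let $W_c$, $c\in\cC$, be complex $r\times r$ matrices with $\|W_c\|\leq1$. If $\omega$ is uniform on $(\RR/\ZZ)^{2K\times2K}$, then
\[\EE_\omega\big\|\EE_{c\in\cC}\,\chi(c'\cdot\omega c'')W_c\big\|\lesssim L^{-199}.\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the matrix inside the norm. Expanding as before, $\EE\tr[(\Phi\Phi^*)^K]$ is at most $r$ times the probability that independent uniform $c_1,\dots,c_{2K}\in\cC$ satisfy
\begin{equation}\label{eq:relation}
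\sum_{j=1}^{2K}(-1)^jc_j'(c_j'')^\tp=0.
\end{equation}
A subspace of $\RR^{2K}$ of dimension at most $K$ projects injectively to some $K$ coordinates, so it contains $c_j'$ with probability at most $Q^{-K}$. If all the $c_j'$ span a space of dimension at most $K$, then at least $K$ of them lie in the span of their predecessors, and each such span has dimension at most $K$. This has probability at most $4^KQ^{-K^2}$.

Otherwise, condition on all the $c_j'$ and select $K$ indices for which they are linearly independent. Given the remaining $c_j''$, equation \eqref{eq:relation} determines $c_j''$ for the selected indices, so it holds with probability at most $Q^{-2K^2}$. Altogether, $\EE\|\Phi\|\lesssim(rQ^{-K^2})^{1/(2K)}\leq L\cdot L^{-200}$.
\end{proof}

\textbf{4. Cutting $X$ into fibers.} Suppose that \eqref{eq:goal} fails. Lemma \ref{lemma:normalize} gives matrices $A_{x,u}$ and $B_g$ of size $r\leq L^{-4200}|X|$. Put
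\[\bar A_x=\EE_{u\in G}A_{x,u},\qquad X'=\{x\in X:\tr\bar A_x\leq2r\},\qquad\delta=L^{-2099}.\]
Since $\EE_{x\in X}\bar A_x=I$, Markov's inequality gives $|X'|\geq|X|/2$. Also $r^{1/(2K)}(r/|X|)^{1/2}\leq\delta$. Hence, for either distribution of $\omega$ in Lemma \ref{lemma:moment1},
\begin{equation}\label{eq:small}
\EE_\omega\Big\|\sum_{x\in X'}\chi(\omega\cdot x)M_x\Big\|\lesssim\delta\qquad\text{whenever }0\preceq M_x\preceq\bar A_x/|X|\text{ for all }x\in X'.
\end{equation}

A matrix $H\in\{0,\dots,Q-1\}^{4K\times k}$ maps $X$ into $\cC$, and so divides $X'$ into the fibers
\[X_c=\{x\in X':Hx=c\},\qquad c\in\cC.\]
Call $c$ \textit{heavy} if $|X_c|\geq|X|/(4|\cC|)$.

\begin{lemma}\label{lemma:fibers}
We can choose $H$ so that the proportion of heavy elements in $\cC$ is $\gtrsim L^{-4}$, and $\|\EE_{x\in X_c}\bar A_x\|\lesssim L^4$ for every heavy $c$.
\end{lemma}

\begin{proof}
Replace the condition $Hx=c$ by the weaker condition $Hx\equiv c\pmod Q$, and expand its indicator function in characters. For every $c$ this gives
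\[\Big\|\sum_{x\in X_c}\frac{\bar A_x}{|X|}\Big\|\leq Q^{-4K}\sum_{\gamma\in(\ZZ/Q\ZZ)^{4K}}\Big\|\sum_{x\in X'}\chi\Big(\frac{H^\tp\gamma}{Q}\cdot x\Big)\frac{\bar A_x}{|X|}\Big\|.\]
The right side does not depend on $c$. The norm for $\gamma=0$ is at most 1. If $H$ is uniformly random and $\gamma\neq0$, then $H^\tp\gamma/Q$ is uniform on $(Q^{-1}\ZZ/\ZZ)^k$. By \eqref{eq:small}, the right side has expectation $\lesssim Q^{-4K}+\delta\lesssim Q^{-4K}$.

The same argument applies with the scalar 1 in place of $\bar A_x$, where Lemma \ref{lemma:moment1} gives the bound $|X|^{-1/2}\leq\delta$. So some $H$ satisfies, for all $c$, both
\[\Big\|\sum_{x\in X_c}\bar A_x\Big\|\lesssim Q^{-4K}|X|\qquad\text{and}\qquad|X_c|\lesssim Q^{-4K}|X|.\]
The heavy fibers contain at least $|X|/4$ points in total, so there are $\gtrsim Q^{4K}$ of them. Both assertions now follow from $|\cC|\lesssim L^4Q^{4K}$.
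\end{proof}

Fix this $H$. Let $a\in[0,T]^{4\times k}$, and let $s=(s_1,\dots,s_4)$ with $s_i\in[0,T]^{2K\times2K}$. Averages over $a$ or $s$ will be uniform on these boxes. For $c\in\RR^{4K}$, write $s(c)=(c'\cdot s_ic'')_{i=1}^4\in\RR^4$. For $x\in X$ and $c\in\cC$, both $|ax|$ and $|s(c)|$ are $\lesssim Tq^{802}$. As $R=Tq^K$ and $q$ is large,
\begin{equation}\label{eq:range}
|ax|\leq R/2\qquad\text{and}\qquad|s(c)|\leq R/2.
\end{equation}
For $b\in G$, the map $F(x)=ax+s(Hx)+b$ has degree at most 2. Let $B_{a,s,b}$ be the matrix assigned to $p(u-F(x))$. By Lemma \ref{lemma:normalize} and \eqref{eq:range},
\begin{equation}\label{eq:slack}
\tr(A_{x,u}B_{a,s,b})=p(u-ax-s(Hx)-b)\qquad\text{and}\qquad\tr B_{a,s,b}\lesssim R^4.
\end{equation}

\medskip

\textbf{5. Averaging the factorization.} On a fiber $X_c$, the term $s(Hx)$ is constant. We can therefore cancel $ax$ by the choice of $u$, and cancel $s(Hx)$ by the choice of $b$, independently of each other. To round these choices to $G$, we use the function
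\[\phi(z)=\prod_{i=1}^4\max\{0,1-|z_i|\}.\]
If $|z|\leq R$, then the weights $\phi(z-u)$, $u\in G$, sum to 1 and vanish unless $|z-u|<1$. For $y\in Y$ and $j\in\{0,1\}$, define the psd matrices
\begin{align*}
U_y(a,c)&=\EE_{x\in X_c}\sum_{u\in G}\phi(\theta y+ax-u)\,A_{x,u}&&\text{for heavy }c,\\
V_j(a,c)&=\EE_s\sum_{b\in G}\phi(j\theta e_1-s(c)-b)\,B_{a,s,b}&&\text{for all }c\in\cC,
\end{align*}
and let $\Delta(a,c)=\sum_y\lambda_yU_y(a,c)$.

By \eqref{eq:range}, both inner sums are convex combinations. If $x\in X_c$, and $u$ and $b$ have nonzero weights, then $u-ax-s(Hx)-b$ is within distance 2 of $\theta y-j\theta e_1$. So \eqref{eq:slack} shows that these matrices satisfy \eqref{eq:local}, and that $\tr V_0(a,c)\lesssim R^4$. Lemma \ref{lemma:obstruction} gives
\begin{equation}\label{eq:lower}
R^4\,\|\Delta(a,c)\|^2\,\|V_0(a,c)-V_1(a,c)\|_1\gtrsim1\qquad\text{for every $a$ and every heavy $c$.}
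\end{equation}

\medskip

\textbf{6. The averages vary slowly.} We will contradict \eqref{eq:lower} by using the Fourier representation
\[\phi(z)=\int_{\RR^4}\mu(\xi)\chi(\xi\cdot z)\,d\xi,\qquad\mu(\xi)=\prod_{i=1}^4\Big(\frac{\sin\pi\xi_i}{\pi\xi_i}\Big)^2.\]
Here $0\leq\mu\leq1$ and $\int\mu=1$. Call $\xi$ \textit{low} if $|\xi|<1/T$, and \textit{high} otherwise. The low frequencies form a set of volume $16T^{-4}$.

A uniform point of an interval of length at least 1 has density at most 2 after reduction modulo 1. Applying this to a summand with $|\xi_i|\geq1/T$ gives the following fact.
\begin{itemize}
\item[$(*)$] If $\xi$ is high and $w_1,\dots,w_4$ are independent and uniform on $[0,T]^m$, then $\sum_i\xi_iw_i$ modulo 1 has density at most $2^m$ on $(\RR/\ZZ)^m$.
\end{itemize}

\begin{lemma}\label{lemma:U}
For every heavy $c$, we have $\EE_a\|\Delta(a,c)\|\lesssim L^{12}R^{-4}$.
\end{lemma}

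\begin{proof}
Let $\kappa(\xi)=\sum_y\lambda_y\chi(\theta\,\xi\cdot y)$. Taylor's theorem and Lemma \ref{lemma:weights} give $|\kappa(\xi)|\lesssim\min\{1,|\xi|^4\}$. We have
\[\Delta(a,c)=\int\mu(\xi)\kappa(\xi)\,\Psi(a,\xi)\,d\xi,\qquad\Psi(a,\xi)=\sum_{u\in G}\chi(-\xi\cdot u)\,\EE_{x\in X_c}\,\chi(a^\tp\xi\cdot x)A_{x,u}.\]

For psd matrices $M_j$ and complex numbers $z_j$ of modulus 1, the Cauchy-Schwarz inequality gives $\|\sum_jz_jM_j\|\leq\|\sum_jM_j\|$. Thus, by Lemma \ref{lemma:fibers},
\[\|\Psi(a,\xi)\|\leq|G|\cdot\|\EE_{x\in X_c}\bar A_x\|\lesssim R^4L^4.\]
The low frequencies therefore contribute $\lesssim T^{-4}\cdot T^{-4}\cdot R^4L^4=L^{12}R^{-4}$.

Now let $\xi$ be high. By $(*)$ applied to the rows of $a$, the vector $\omega=a^\tp\xi$ modulo 1 has density at most $2^k$. For each $u$, apply \eqref{eq:small} with $M_x=A_{x,u}/(|X||G|)$ for $x\in X_c$ and $M_x=0$ otherwise. Since $c$ is heavy,
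\[\EE_a\|\Psi(a,\xi)\|\lesssim|G|\cdot\frac{|X||G|}{|X_c|}\cdot\delta\lesssim R^8|\cC|\,\delta\lesssim L^{320+1604-2099}\leq R^{-4}.\]
As $\int\mu=1$, the high frequencies contribute $\lesssim R^{-4}$.
\end{proof}

\begin{lemma}\label{lemma:V}
For every $a$, we have $\EE_{c\in\cC}\|V_0(a,c)-V_1(a,c)\|_1\lesssim L^{-35}R^4$.
\end{lemma}

\begin{proof}
Let $N_c(\xi,b)=\EE_s\,\chi(-\xi\cdot s(c))B_{a,s,b}$. Then
\[V_0(a,c)-V_1(a,c)=\int\mu(\xi)\big(1-\chi(\theta\xi_1)\big)\sum_{b\in G}\chi(-\xi\cdot b)\,N_c(\xi,b)\,d\xi.\]
By \eqref{eq:slack}, $\|N_c(\xi,b)\|_1\lesssim R^4$. For low $\xi$, we also have $|1-\chi(\theta\xi_1)|\lesssim1/T$. So the low frequencies contribute $\lesssim T^{-5}R^8=L^{-35}R^4$.

Now fix a high $\xi$ and some $b\in G$. Choose unitary matrices $W_c$ with $\|N_c(\xi,b)\|_1=\tr(W_cN_c(\xi,b))$. They do not depend on $s$. With $\omega=-\sum_i\xi_is_i$, we obtain
\begin{align*}
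\EE_{c\in\cC}\|N_c(\xi,b)\|_1&=\EE_s\tr\Big[\big(\EE_{c\in\cC}\,\chi(c'\cdot\omega c'')W_c\big)B_{a,s,b}\Big]\\
&\lesssim R^4\,\EE_s\big\|\EE_{c\in\cC}\,\chi(c'\cdot\omega c'')W_c\big\|\ \lesssim\ R^4L^{-199},
\end{align*}
where the last step uses $(*)$ and Lemma \ref{lemma:moment2}. After summing over $b$, the high frequencies contribute $\lesssim R^8L^{-199}=L^{-39}R^4$.
\end{proof}

Choose $a$ uniformly, and independently choose $c$ uniformly among the heavy elements. By Lemma \ref{lemma:fibers}, restricting to heavy $c$ increases the average in Lemma \ref{lemma:V} by a factor $\lesssim L^4$. By Lemma \ref{lemma:U} and Markov's inequality, some pair $(a,c)$ satisfies both
\[\|\Delta(a,c)\|\lesssim L^{12}R^{-4}\qquad\text{and}\qquad\|V_0(a,c)-V_1(a,c)\|_1\lesssim L^{-31}R^4.\]
For this pair, the left side of \eqref{eq:lower} is $\lesssim L^{24-31}=L^{-7}$. This is a contradiction for large $q$, and \eqref{eq:goal} is proved.

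\medskip

\textbf{7. Passing to a simplicial polytope.} Given a large $n$, take the largest prime $q$ with $|X||G|\leq n$. By Bertrand's postulate, $L^{2K}\leq n\lesssim L^{2K+160}$. Hence $n^{1-2200/K}\lesssim L^{2K-4240}$, and \eqref{eq:goal} gives $\sxc(P)\geq n^{1-2200/K}$ for large $n$.

Enlarge $X\times G$ to a set of $n$ points by adding distinct points very close to one of its elements. The image of this set under $\nu$ is in convex position. Regard it as a subset of $\RR^d$ and apply a small generic perturbation. The result is the vertex set of a simplicial $d$-polytope. Making these changes smaller and smaller, we obtain simplicial $d$-polytopes $P_1,P_2,\dots$ with $n$ labeled vertices, such that each labeled vertex converges to a vertex of $P$, and each vertex of $P$ is such a limit.

Suppose that $\sxc(P_j)<\sxc(P)$ for all $j$. Extend the slack function $g$ of each facet of $P$ to an affine function on $\RR^d$. There are numbers $\eta_j\to0$ such that all the functions $g+\eta_j$ are nonnegative on $P_j$. Apply Lemma \ref{lemma:normalize} to $P_j$. The matrices assigned to the vertices and to the functions $g+\eta_j$ have traces bounded independently of $j$. Along a subsequence, they have a constant size and converge. The limits give a psd factorization of the slack matrix of $P$ of size less than $\sxc(P)$, contrary to Theorem \ref{thm:factorization}.

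So $\sxc(P_j)\geq\sxc(P)$ for some $j$, and Theorem \ref{thm:construction} follows. \qed

\end{document}
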